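# Weak Morita equivalence and the tensor decompositions of infinite tensor product factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Isono's unique factorization theorem for infinite tensor products identifies the pieces of a second decomposition when they are semiprime. We remove every assumption on the second decomposition: each piece is a subproduct of the original product, up to tensoring with the amenable III₁ factor. For full components of type II₁ or III₁ we obtain actual isomorphisms. We also enlarge the class of components, which need be neither full nor prime. The main tool is a general theorem: two factors related by a bimodule that is invertible up to weak equivalence become isomorphic after tensoring with the amenable III₁ factor.

## 1. Introduction

All von Neumann algebras have separable predual, and all index sets and acting groups are countable. We write $R$, $R_\lambda$, $R_\infty$ for the amenable factors of types II₁, III$_\lambda$, III₁.

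A subfactor $P\subset N$ is a *tensor factor* if $N=P\otimes P^c$, where $P^c=P'\cap N$. We use three relations:

- $P\preceq Q$ is Popa's intertwining relation.
- $P\lessdot Q$ (relative amenability) means that there is a conditional expectation, not necessarily normal, from $\langle N,Q\rangle$ onto $P$.
- $P\equiv Q$ means that $P\lessdot Q$ and $Q\lessdot P$.

We study products
$$M=\bigotimes_{i\in I}(M_i,\varphi_i)\otimes M_0,\tag{1}$$
where $I\ne\emptyset$, the $M_i$ are non-amenable factors with faithful normal states, and $M_0$ is an amenable factor. For $S\subset I$ put $M_S=\bigotimes_{i\in S}(M_i,\varphi_i)$.

### Previous results

For finite products, unique prime factorization goes back to Ozawa and Popa [OP]. It was extended to type III and to biexact factors in [HI, DP, Is25], and to further full factors in [IM]. Drimbe [Dr] treated certain finite products of II₁ factors with property Gamma.

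For infinite products, Isono [Is17] introduced a class $\mathcal P$ of prime factors. A non-amenable factor $L$ with large centralizer is in $\mathcal P$ if, whenever $L\otimes B=P\otimes Q$ and $B$ has large centralizer, either $P\preceq B$ or $Q$ is amenable relative to $B$. His main theorem is the following.

> Suppose that all $M_i\in\mathcal P$ and $M=\bigotimes_{j\in J}(N_j,\psi_j)\otimes N_0$, with the $N_j$ non-amenable and $N_0$ amenable. Then there is an injection $\sigma:J\to I$ with $M_{\sigma(j)}\preceq N_j$. If every $N_j$ is semiprime, then $\sigma$ is bijective and $N_j$ is stably isomorphic to the tensor product of $M_{\sigma(j)}$ and an amenable factor.

Here *semiprime* means not a tensor product of two non-amenable factors. Ding and Drimbe [DD] later proved unique prime factorization for infinite products of biexact factors, removing the W\*CBAP assumption from Isono's examples.

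These are the best results I know for infinite products. They do not identify a general tensor factor of $M$, even when every $M_i$ is $L(\mathbb F_2)$.

### New results

Call a non-amenable tensor factor $L\subset N$ *indivisible in $N$* if every decomposition $N=P\otimes Q$ satisfies $P\lessdot L^c$ or $Q\lessdot L^c$. Our hypothesis on (1) is

$$(*)\qquad\text{each }M_i\otimes1\text{ is indivisible in }M\otimes M.$$

**Theorem A.** *Assume $(*)$. Let $M=\bigotimes_{j\in J}(N_j,\psi_j)$ be any finite or infinite tensor decomposition. There is a unique partition $I=\bigsqcup_j I_j$, with empty parts allowed, such that $N_j\equiv M_{I_j}$ for all $j$. Moreover,*
$$N_j\otimes R_\infty\cong M_{I_j}\otimes R_\infty .$$

**Theorem B.** *Assume in addition that all $M_i$ are full, and fix $j$.*

1. *We have $M_F\preceq N_j$ for every finite $F\subset I_j$. If $I_j$ is finite, then $N_j$ is stably isomorphic to the tensor product of $M_{I_j}$ and an amenable factor.*
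2. *If $I_j$ is infinite, and $N_j$ and all $M_i$ with $i\in I_j$ are of type II₁, then $N_j\cong\bigotimes_{i\in I_j}(M_i,\tau)$.*
3. *If infinitely many $M_i$ with $i\in I_j$ are of type III₁, then $N_j\cong M_{I_j}$.*

**Theorem C.** *Condition $(*)$ holds, for all choices of $\varphi_i$ and $M_0$, in each of the following cases.*

1. *Each $M_i$ either lies in $\mathcal P$ or has the form $D\rtimes\Gamma$. Here $\Gamma$ is a weakly amenable biexact group, for example a hyperbolic group, acting arbitrarily on an amenable von Neumann algebra $D$.*
2. *Each $M_i$ is biexact in the sense of [DP].*
3. *Each $M_i$ is a Bernoulli crossed product $(D,\varphi)^{\otimes\Gamma}\rtimes\Gamma$, with $\Gamma$ non-amenable and $D\neq\mathbb C$ arbitrary.*

These theorems contain Isono's theorem (Remark 4.3). The crossed products in C(1) may be McDuff or of type III₀. Some stabilization is unavoidable in Theorem A, since amenable tensor factors can be moved from one piece to another.

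For example, let $L=L(\mathbb F_2)$. Every tensor factor of $\bigotimes_{\mathbb N}(L,\tau)$ is isomorphic to one of
$$M_n(\mathbb C),\qquad R,\qquad (L^{\otimes k})^t,\qquad L^{\otimes k}\otimes R,\qquad \textstyle\bigotimes_{\mathbb N}(L,\tau).$$

The isomorphisms come from the following theorem, which has no rigidity hypothesis. Here $\sim$ denotes weak equivalence of bimodules.

**Theorem D.** *Let $A,B$ be factors and $H$ a separable $A$-$B$-bimodule such that*
$$H\otimes_B\overline H\sim L^2A,\qquad \overline H\otimes_AH\sim L^2B .$$
*Then $A\otimes R_\infty\cong B\otimes R_\infty$. If $A$ and $B$ are of type II₁, then $A\otimes R\cong B\otimes R$.*

**Corollary E.** *Let $M$ and $N$ be products as in Theorem C, with components $(M_i)_{i\in I}$ and $(N_j)_{j\in J}$. Then $M\otimes R_\infty\cong N\otimes R_\infty$ if and only if there is a bijection $\pi:J\to I$ with $N_j\otimes R_\infty\cong M_{\pi(j)}\otimes R_\infty$ for all $j$.*

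The proof of Theorem D combines Haagerup's method for injective factors [Ha89] with an Elliott intertwining on the standard Hilbert spaces. Theorem A also uses the flip automorphisms of Isono and Marrakchi [IM].

## 2. Known facts

We use the standard form $(L^2A,J,L^2A_+)$ and write $\xi_\varphi$ for the positive vector of a normal state $\varphi$. The *marginals* of a unit vector $\zeta$ in a bimodule are the states $x\mapsto\langle x\zeta,\zeta\rangle$ and $y\mapsto\langle\zeta y,\zeta\rangle$. Weak containment, written $\prec$, is preserved by restriction and by Connes fusion [AD].

**(F1)** Let $H\prec K$ and let $\zeta\in H$ be a unit vector. There is a net of unit vectors $\zeta^i$ in finite multiples of $K$ with $\langle x\zeta^iy,\zeta^i\rangle\to\langle x\zeta y,\zeta\rangle$ for all $x,y$. By Mazur's theorem we can arrange that both marginals converge in norm.

When the marginals converge in norm, it suffices to check convergence of coefficients on σ-weakly dense \*-subalgebras. Hence external tensor products preserve weak containment.

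**(F2)** For a factor $A$ we have $L^2A\otimes L^2A\prec L^2A$. The reverse containment characterizes amenability, also for non-factors. More generally, for $A\subset N$ we have $L^2A\prec{}_AL^2N_A$ if and only if there is a conditional expectation $N\to A$ [BMO, Corollary A.2].

**(F3)** If $A$ is full, every bimodule weakly equivalent to $L^2A$ contains $L^2A$ [BMO, Proposition 3.2]. Finite tensor products of full factors are full [HMV].

**(F4)** [IM, §§2–3] Let $P\subset N$ be a tensor factor and $Q\subset N$ a subalgebra with expectation. Then $P\preceq Q$ if and only if $L^2P\subset L^2N\otimes_QL^2N$ as $P$-bimodules.

If $Q$ is also a tensor factor, let $\sigma_Q\in\operatorname{Aut}(N\otimes N)$ exchange the two copies of $Q$ and fix both copies of $Q^c$. The following are then equivalent:

- $P\preceq Q$;
- $Q^c\preceq P^c$;
- $\sigma_Q(P\otimes1)\preceq1\otimes N$;
- $P\sim_sD$ for some tensor factor $D$ of $Q$.

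Here $P\sim_sD$ means that $P\otimes F_1$ and $D\otimes F_1$ are unitarily conjugate in $N\otimes F_1\otimes F_2$, where $F_1,F_2$ are I$_\infty$ factors.

**(F5)** On a III₁ factor, any two faithful normal states are approximately unitarily conjugate in norm [CS]. Consequently an infinite product of III₁ factors does not depend on the states [Is17, Proposition 2.4].

Every III₁ factor $D$ has a faithful normal state $\chi$ with $D_\chi'\cap D=\mathbb C$. This follows from [Ha87, Theorem 3.1] and the solution of the bicentralizer problem [HM, Theorem C]. Thus every factor has large centralizer [Is17, Lemma 2.1].

For $r$-tuples $\xi,\eta$ of vectors in $L^2N$, put
$$d(\xi,\eta)=\inf_{u\in\mathcal U(N)}\max_k\|u\eta_ku^*-\xi_k\|.$$
For a family of vectors indexed by a measure space, put $|||\zeta|||=(\int\|\zeta_z\|^2dz)^{1/2}$.

**(F6) Haagerup's theorem** [Ha89, Theorem 2.3]. For all $r$ and $\varepsilon>0$ there is $\delta>0$, independent of $N$, with the following property. Let $\xi,\eta$ be $r$-tuples of unit vectors in $L^2N$. Suppose that a family $a=(a_z)$ in $N$ satisfies
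$$\int a_z^*a_z\,dz=\int a_za_z^*\,dz=1,\qquad |||a\eta_k-\xi_ka|||<\delta\quad(k\le r).$$
Then $d(\xi,\eta)<\varepsilon$.

Haagerup states this for sums. The integral form follows from Parseval's identity, after expanding $z\mapsto a_z$ in an orthonormal basis of scalar functions.

## 3. Proof of Theorem D

A *morphism* $A\to B$ is a pair $(\theta,V)$, where $\theta:A\to B$ is a unital normal \*-homomorphism and $V:L^2A\to L^2B$ is an isometry with $Vx=\theta(x)V$ for $x\in A$. Morphisms can be composed. They can also be conjugated by $u\in\mathcal U(B)$, which gives $(\operatorname{Ad}u\circ\theta,\ uV(\cdot)u^*)$.

A sequence $(\theta_n,V_n)$ is *asymptotically positive* if
$$\operatorname{dist}(V_n\eta,L^2B_+)\to0\qquad\text{for all }\eta\in L^2A_+.$$
Since the positive cone spans $L^2A$, this implies $JV_n-V_nJ\to0$ strongly.

We use the following notation twice. Let $\zeta=(\zeta_j)$ be a unit vector in a finite multiple of $L^2B$, with faithful left and right marginals $\alpha,\beta$ on $B$. The isometries $\xi_\beta y\mapsto\zeta y$ and $x\xi_\alpha\mapsto x\zeta$ give $a_j,b_j\in B$ with
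$$\zeta_j=a_j\xi_\beta=\xi_\alpha b_j,\qquad \sum_j a_j^*a_j=\sum_j b_jb_j^*=1.\tag{2}$$
The ucp map $T(x)=\sum_j a_j^*xa_j$ satisfies $\beta\circ T=\alpha$. When applying (F1), we can make the marginals faithful by adjoining a small multiple of a cyclic separating vector and normalizing.

### Existence

**Lemma 3.1.** *Let $\iota:A\subset B$ be an inclusion with $L^2A\prec{}_AL^2B_A$. Then there is an asymptotically positive sequence $(\iota,V_n)$.*

*Proof.* We use self-polar forms, an idea of Haagerup (compare the appendix of [BMO]). Put
$$s_\alpha(x,y)=\langle x\xi_\alpha y^*,\xi_\alpha\rangle,\qquad s_\alpha(x)=s_\alpha(x,x)=\|\Delta_\alpha^{1/4}x\xi_\alpha\|^2.$$
These forms depend continuously on $\alpha$. They satisfy the standard monotonicity inequality $s_\beta(T(x))\le s_{\beta\circ T}(x)$ for normal ucp maps $T$ [Pe].

For $\zeta$ as in (2) and $x\in A$, Cauchy–Schwarz and monotonicity give
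$$|\langle x\zeta x^*,\zeta\rangle|^2=|s_\beta(T(x),x)|^2\le s_\alpha(x)s_\beta(x).$$
Monotonicity for the inclusion gives $s_\alpha(x)\le s_{\alpha|A}(x)$ and $s_\beta(x)\le s_{\beta|A}(x)$.

Fix a faithful normal state $\varphi$ on $A$, and let $\zeta^i$ approximate $\xi_\varphi$ as in (F1). The left side above tends to $s_\varphi(x)^2$, while $\alpha_i|_A$ and $\beta_i|_A$ tend to $\varphi$ in norm. Hence $s_{\alpha_i}(x)\to s_\varphi(x)$. By polarization, $s_{\alpha_i}(x,y)\to s_\varphi(x,y)$ for $x,y\in A$.

Define isometries by $V_i(x\xi_{\alpha_i|A})=x\xi_{\alpha_i}$. Then $V_ix\xi_\varphi-x\xi_{\alpha_i}\to0$, and convergence of the forms says that $V_i^*JV_i\to J$ weakly. Since the $V_i$ are isometries, $JV_i-V_iJ\to0$ strongly. Therefore
$$V_i(xJx\xi_\varphi)-xJx\xi_{\alpha_i}\to0\qquad(x\in A).$$
The vectors $xJx\xi_{\alpha_i}$ are positive, and the vectors $xJx\xi_\varphi$ are dense in $L^2A_+$. By separability we can select a sequence. ∎

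### Uniqueness

**Lemma 3.2.** *Let $(\theta_n,V_n)$ be asymptotically positive. Let $\varphi,\beta_n$ be faithful normal states with $V_n\xi_\varphi-\xi_{\beta_n}\to0$. Then for all $x\in A$ and $t\in\mathbb R$,*
$$\big\|\big(\sigma_t^{\beta_n}(\theta_n(x))-\theta_n(\sigma_t^\varphi(x))\big)\xi_{\beta_n}\big\|\to0 .$$

*Proof.* Write $\Delta=\Delta_\varphi$ and $\Delta_n=\Delta_{\beta_n}$. For $\eta=x\xi_\varphi$ and $\eta_n=\theta_n(x)\xi_{\beta_n}$, we have $\eta_n-V_n\eta\to0$ and
$$\Delta_n^{1/2}\eta_n-V_n\Delta^{1/2}\eta=J\theta_n(x^*)\xi_{\beta_n}-V_nJx^*\xi_\varphi\to0.$$
Since $(1+\Delta^{1/2})A\xi_\varphi$ is dense, it follows that
$$(1+\Delta_n^{1/2})^{-1}V_n-V_n(1+\Delta^{1/2})^{-1}\to0\quad\text{strongly}.$$
By polynomial approximation, $h(\Delta_n)V_n-V_nh(\Delta)\to0$ strongly for $h\in C_c(0,\infty)$. Apply this to $h(\lambda)$ and to $\lambda^{it}h(\lambda)$. The ranges of the $h(\Delta)$ have dense union, so $\Delta_n^{it}V_n-V_n\Delta^{it}\to0$ strongly. Now evaluate at $x\xi_\varphi$. ∎

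**Proposition 3.3.** *Let $A\cong A\otimes R_\infty$. Let $(\theta_n,V_n):A\to A$ be asymptotically positive, with ${}_{\theta_n}L^2A\prec L^2A$ for all $n$. Then $d(\eta,V_n\eta)\to0$ for every finite tuple $\eta$ in $L^2A$.*

*Proof.* Fix a faithful normal state $\varphi$. By linearity and density we may assume $\eta=(x\xi_\varphi)_{x\in F}$, where $F$ is a finite set of unitaries. Fix $\varepsilon>0$, take $\delta$ from (F6) for $r=|F|$, and put $\rho=\delta/3$.

*Step 1: approximate intertwiners.* Choose faithful normal states $\psi_n$ with $V_n\xi_\varphi-\xi_{\psi_n}\to0$. Then $\psi_n\circ\theta_n\to\varphi$ in norm.

For fixed $n$, apply (F1) to $\xi_{\psi_n}\in{}_{\theta_n}L^2A$, and write the approximating vectors as in (2). Along this net, $\alpha\to\psi_n\circ\theta_n$ and $\beta\to\psi_n$ in norm. Since $\xi_{\psi_n}A$ is dense, $T(x)\to\theta_n(x)$ weakly for all $x$. Expanding the square shows that $\sum_j\|(xa_j-a_j\theta_n(x))\xi_\beta\|^2\to0$ along the net.

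We can therefore choose one such vector for each $n$ so that $\alpha_n\to\varphi$, $\ \xi_{\beta_n}-V_n\xi_\varphi\to0$, and
$$\Big(\sum_j\|(xa_j-a_j\theta_n(x))\xi_{\beta_n}\|^2\Big)^{1/2}\to0\qquad(x\in A).\tag{3}$$
It suffices to arrange (3) on a countable $\|\cdot\|_\varphi$-dense set, because the limsup of the left side is a seminorm bounded by $2\|x\xi_\varphi\|$. From now on we suppress $n$.

*Step 2: spectral decomposition.* Let $\Delta=e^{\mathsf L}$ be the relative modular operator, with $\Delta^{1/2}a\xi_\beta=\xi_\alpha a$. Put $\sigma_t(a)=[D\alpha:D\beta]_t\,\sigma_t^\beta(a)$. Then
$$\Delta^{it}a\xi_\beta=\sigma_t(a)\xi_\beta,\qquad\Delta^{it}\xi_\alpha a=\xi_\alpha\sigma_t(a),\qquad\sigma_t(xay)=\sigma^\alpha_t(x)\sigma_t(a)\sigma^\beta_t(y).$$
For $f\in C_c^\infty(\mathbb R)$ with unitary Fourier transform $\hat f$, put
$$a[f,s]=(2\pi)^{-1/2}\int\hat f(t)e^{-ist}\sigma_t(a)\,dt.$$
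Thus $a[f,s]\xi_\beta=f(\mathsf L-s)a\xi_\beta$ and $\xi_\alpha a[f,s]=f(\mathsf L-s)\xi_\alpha a$.

Choose $f$, independently of $n$, supported where $|e^{r/2}-1|<\rho$, such that both $f$ and $g(r)=e^{r/2}f(r)$ have $L^2$-norm one. A suitable translate of a narrow bump works, by the intermediate value theorem.

Put $a_j(s)=a_j[f,s]$. Then
$$a_j(s)\xi_\beta=f(\mathsf L-s)\zeta_j,\qquad e^{-s/2}\xi_\alpha a_j(s)=g(\mathsf L-s)\zeta_j=\xi_\alpha b_j[g,s].$$
In particular $e^{-s/2}a_j(s)=b_j[g,s]$. Plancherel's theorem and (2) give
$$\sum_j\int a_j(s)^*a_j(s)\,ds=1,\qquad\sum_j\int e^{-s}a_j(s)a_j(s)^*\,ds=1.\tag{4}$$

With norms taken over $(j,s)$, the spectral theorem gives
$$|||a_j(s)\xi_\beta-e^{-s/2}\xi_\alpha a_j(s)|||=\|f-g\|_2\le\rho.$$
For $x\in F$, Plancherel's theorem also gives
$$|||(xa_j(s)-a_j(s)\theta(x))\xi_\beta|||^2=\int|\hat f(t)|^2\sum_j\big\|\big(\sigma^\alpha_{-t}(x)a_j-a_j\sigma^\beta_{-t}(\theta(x))\big)\xi_\beta\big\|^2dt.$$
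The sum is at most $4$. For each $t$ it tends to zero as $n\to\infty$. To see this, apply Lemma 3.2 to $(\theta_n,V_n)$ and to the identity morphism with the states $\alpha_n$, and then apply (3) to $\sigma^\varphi_{-t}(x)$. By dominated convergence,
$$|||a_j(s)\theta(x)\xi_\beta-e^{-s/2}x\xi_\alpha a_j(s)|||\le\rho+o(1).\tag{5}$$

*Step 3: cancelling the weight $e^{-s}$.* Choose a rational $\mu\in(0,1)$ with $\mu^{-1/2}<1+\rho$, and let $\omega$ be the Powers state on $R_\mu$. For each $m\in\mathbb Z$ there is a finite family $(c_l)$ in $R_\mu$ with
$$\sum_l c_l^*c_l=1,\qquad\sum_l c_lc_l^*=\mu^m,\qquad\xi_\omega c_l=\mu^{m/2}c_l\xi_\omega.$$
Indeed, take an isometry $v$ with $\xi_\omega v=\mu^{1/2}v\xi_\omega$. For $m\geq0$, the projection $v^mv^{*m}$ has rational trace $\mu^m$ in the centralizer, which is a II₁ factor. So there are unitaries $u_1,\dots,u_k$ in the centralizer that average it to $\mu^m1$. Take $c_l=k^{-1/2}u_lv^m$. For $-m$, take $\mu^{-m/2}c_l^*$.

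For $s\in\mathbb R$, write $e^{-s}=t\mu^m+(1-t)\mu^{m+1}$ with $0<t\le1$. Join the families for $m$ and $m+1$, multiplied by $\sqrt t$ and $\sqrt{1-t}$ respectively. This gives a Borel family $c_l(s)$ with
$$\sum_l c_l(s)^*c_l(s)=1,\qquad\sum_l c_l(s)c_l(s)^*=e^{-s},$$
$$\sum_l\|\xi_\omega c_l(s)-e^{-s/2}c_l(s)\xi_\omega\|^2\le\rho^2e^{-s}.$$

Put $w_{j,l,s}=a_j(s)\otimes c_l(s)$. By (4), $\int w^*w=\int ww^*=1$. Omitting indices, we have
$$\begin{aligned}w(\theta(x)\xi_\beta\otimes\xi_\omega)-(x\xi_\alpha\otimes\xi_\omega)w={}&(a\theta(x)\xi_\beta-e^{-s/2}x\xi_\alpha a)\otimes c\xi_\omega\\&+x\xi_\alpha a\otimes(e^{-s/2}c\xi_\omega-\xi_\omega c).\end{aligned}$$
By (5) and (4), this has $|||\cdot|||$-norm at most $2\rho+o(1)$. So (F6) gives $d(\eta\otimes\xi_\omega,V_n\eta\otimes\xi_\omega)<2\varepsilon$ in $A\otimes R_\mu$ for large $n$.

*Step 4: removing $R_\mu$.* Write $A=A_0\otimes(R_\mu,\omega)^{\otimes\mathbb N}$. Inserting the extra copy of $R_\mu$ at a distant position gives an isomorphism $A\otimes R_\mu\to A$. For any finitely many given vectors $\zeta$, the position can be chosen so that the standard implementation sends $\zeta\otimes\xi_\omega$ arbitrarily close to $\zeta$. Hence $d(\eta,V_n\eta)\le2\varepsilon$ for large $n$. ∎

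### The intertwining

*Proof of Theorem D.* Tensor $A,B$ with $R_\infty$ and $H$ with $L^2R_\infty$. By (F1) the hypotheses persist, so we may assume that $A$ and $B$ absorb $R_\infty$.

As both factors are of type III, $H\cong{}_\iota L^2B$ and $\overline H\cong{}_\kappa L^2A$ for unital normal homomorphisms $\iota:A\to B$ and $\kappa:B\to A$. Then
$${}_\iota L^2B_\iota\cong H\otimes_B\overline H\cong{}_{\kappa\iota}L^2A$$
is weakly equivalent to $L^2A$, and likewise with $A$ and $B$ exchanged. Lemma 3.1 gives asymptotically positive sequences $(\iota,V_n)$ and $(\kappa,W_n)$.

Call a morphism *admissible* if its homomorphism is a unitary conjugate of $\iota$ or $\kappa$. A composite $(\theta,U):A\to A$ of two admissible morphisms satisfies ${}_\theta L^2A\prec L^2A$.

Fix a finite set $F\subset L^2A$ and $\varepsilon>0$. By Proposition 3.3 and separability, there are a finite set $G\subset L^2A_+$ and $\delta>0$ with the following property. Any such composite satisfying
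$$\operatorname{dist}(U\eta,\text{positive cone})<\delta\qquad(\eta\in G)\tag{6}$$
has a unitary conjugate that moves each vector of $F$ by less than $\varepsilon$. Call any morphism with domain $A$ satisfying (6) *$(F,\varepsilon)$-good*. Make the same definition for domain $B$.

Goodness is invariant under unitary conjugation. If $V:L^2A\to L^2B$ is good, then so is $W_nV$ for large $n$. So let $V$ be admissible and $(F,\varepsilon)$-good, and let $(F',\varepsilon')$ be arbitrary. A unitary conjugate $W$ of some $W_n$ is then $(F',\varepsilon')$-good and satisfies $\|WV\eta-\eta\|<\varepsilon$ on $F$. The same holds with $A$ and $B$ exchanged.

Inductively we obtain admissible morphisms $(\theta_k,U_k)$, alternately $A\to B$ and $B\to A$, and finite sets $F_k$ in their domains, such that:

- $U_k$ is $(F_k,2^{-k})$-good;
- $F_{k+1}\supset F_{k-1}\cup U_kF_k$;
- the odd sets have dense union in $L^2A$, and the even sets have dense union in $L^2B$;
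- $\|U_{k+1}U_k\eta-\eta\|<2^{-k}$ for $\eta\in F_k$.

For $\eta\in F_k$ it follows that $\|U_{k+2}\eta-U_k\eta\|<2^{-k}+2^{-k-1}$. Hence $U_{2k+1}\to V$ and $U_{2k}\to W$ strongly, where $V$ and $W$ are mutually inverse unitaries.

From $U_kx=\theta_k(x)U_k$ we get $\theta_{2k+1}(x)\to VxV^*$ strongly. Thus $VAV^*\subset B$, and similarly $V^*BV\subset A$. This proves the first assertion.

If the original factors are of type II₁, take continuous cores in $A\otimes R_\infty\cong B\otimes R_\infty$. This shows that $A\otimes R$ and $B\otimes R$ are stably isomorphic. They are isomorphic because $R^t\cong R$ for all $t>0$. ∎

## 4. Proof of Theorem A

For a tensor factor $P\subset N$, consider the $N$-bimodule
$$E_P=L^2N\otimes_PL^2N=L^2P\otimes(L^2P^c\otimes L^2P^c).$$
By (F1) and (F2), $E_P\prec L^2N$. Also by (F2), $P\lessdot Q$ means $L^2P\prec{}_P(E_Q)_P$. In particular, $P\lessdot Q$ follows from $P\subset Q$ or from $P\preceq Q$. Moreover, $P\lessdot\mathbb C$ means that $P$ is amenable.

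**Lemma 4.1.** *Let $P,Q$ be tensor factors of $N$.*

1. *$P\lessdot Q$ if and only if $E_P\prec E_Q$. Hence $\lessdot$ is transitive. If $Q=Q_1\otimes Q_2$ with $Q_2$ amenable, then $Q\equiv Q_1$.*
2. *If $P\equiv Q$, then $P\otimes R_\infty\cong Q\otimes R_\infty$.*
3. *If $P$ is full and $P\lessdot Q$, then $P\preceq Q$.*
4. *If $D$ is a tensor factor of another factor $N_1$, then $P\otimes1\lessdot Q\otimes D$ in $N\otimes N_1$ if and only if $P\lessdot Q$.*
5. *Let $N=\bigotimes_{k\in K}(L_k,\omega_k)$ and $S\subset K$. If $P\lessdot L_k^c$ for every non-amenable $L_k$ with $k\notin S$, then $P\lessdot L_S$. In particular, if $P\lessdot Q$ and $P\lessdot Q^c$, then $P$ is amenable.*

Part (3) is due to [IM]. Part (5) is a version of [Is17, Lemmas 3.7 and 3.8].

*Proof.* (1) If $P\lessdot Q$, then
$$E_P\prec L^2N\otimes_PE_Q\otimes_PL^2N=E_P\otimes_NE_Q\otimes_NE_P\prec E_Q.$$
The converse follows by restricting to $P$. The last assertion follows from (F1) and (F2).

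(2), (3) Put $H={}_PL^2N_Q$. Then $H\otimes_Q\overline H={}_P(E_Q)_P$. This is weakly contained in ${}_PL^2N_P$, a multiple of $L^2P$. So $P\lessdot Q$ gives $H\otimes_Q\overline H\sim L^2P$. Now (2) follows from Theorem D, and (3) from (F3) and (F4).

(4) As a $P$-bimodule, $E_{Q\otimes D}=E_Q\otimes E_D$ is a multiple of $E_Q$.

(5) By (1), $P\lessdot L_k^c$ also holds when $L_k$ is amenable. The bimodule $E_P\otimes_NE_P$ is a multiple of $E_P$, and $E_{L_T}\otimes_NE_{L_{T'}}$ is a multiple of $E_{L_{T\cap T'}}$. Hence $E_P\prec E_{L_F^c}$ for each finite $F\subset K\setminus S$.

As an $L_{S\cup F}$-bimodule, $E_{L_F^c}$ is a multiple of $H_F=L^2L_S\otimes L^2L_F\otimes L^2L_F$. Embed $H_F$ in $E_{L_S}$ using the product state vectors on the remaining legs. Let $\mathbb E_F:N\to L_{S\cup F}$ be the state-preserving expectation. Compression to $H_F$ sends $x\otimes y^{\rm op}$ to $\mathbb E_F(x)\otimes\mathbb E_F(y)^{\rm op}$. Therefore
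$$\Big\|\sum_i\mathbb E_F(x_i)\otimes\mathbb E_F(y_i)^{\rm op}\Big\|_{E_P}\le\Big\|\sum_i x_i\otimes y_i^{\rm op}\Big\|_{E_{L_S}}.$$
As $F$ increases to $K\setminus S$, we have $\mathbb E_F(x)\to x$ \*-strongly. Thus $E_P\prec E_{L_S}$. ∎

By part (4), condition $(*)$ implies that each $M_i$ is also indivisible in $M$.

**Lemma 4.2.** *Let $N=\bigotimes_{k\in K}X_k\otimes X_0=\bigotimes_{l\in K'}Y_l\otimes Y_0$, with respect to some product states. Suppose that $X_0,Y_0$ are amenable and that all the other components are indivisible in $N$. Then there is a bijection $\pi:K\to K'$ with $X_T\equiv Y_{\pi(T)}$ for every $T\subset K$.*

*Proof.* Write $k\to l$ if $X_k\lessdot Y_l^c$ fails, and $l\to k$ if $Y_l\lessdot X_k^c$ fails. By Lemma 4.1(5) and non-amenability, every index has an outgoing arrow.

Suppose $k\to l$. Indivisibility of $Y_l$ gives
$$X_k^c\lessdot Y_l^c.\tag{7}$$
Hence no other $k'$ satisfies $k'\to l$. Also $l\to k$, since otherwise $Y_l\lessdot X_k^c\lessdot Y_l^c$ and $Y_l$ would be amenable. By symmetry, the arrows define a bijection $\pi$ and its inverse.

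If $l\notin\pi(T)$, then (7) gives $X_T\subset X_{\pi^{-1}(l)}^c\lessdot Y_l^c$. So $X_T\lessdot Y_{\pi(T)}$ by Lemma 4.1(5). The converse is symmetric. ∎

*Proof of Theorem A.* First let $M=P\otimes Q$. The non-amenable components of $M\otimes M$ are indexed by $I\times\{1,2\}$, and they are indivisible by $(*)$. So are their images under $\sigma_P$. Lemma 4.2 gives a permutation $\pi$ such that
$$\sigma_P((M\otimes M)_T)\equiv(M\otimes M)_{\pi(T)}\qquad\text{for all }T\subset I\times\{1,2\}.$$

Put $S=\{i:\pi(i,1)\in I\times\{2\}\}$. Then
$$\sigma_P(M_S\otimes1)\lessdot1\otimes M,\qquad\sigma_P(M_{I\setminus S}\otimes1)\lessdot M\otimes1.$$
Inside $M\otimes M$ we have $\sigma_P(1\otimes M)=P\otimes Q$ and $\sigma_P(M\otimes1)=Q\otimes P$. Applying $\sigma_P$ and Lemma 4.1(4), we obtain
$$M_S\lessdot P,\qquad M_{I\setminus S}\lessdot Q.$$

Let $i\notin S$. Then $Q\lessdot M_i^c$ is impossible, since $M_i\lessdot Q$ and $M_i$ is non-amenable. Indivisibility gives $P\lessdot M_i^c$. By Lemma 4.1(5), $P\lessdot M_S$. Thus $P\equiv M_S$, and symmetrically $Q\equiv M_{I\setminus S}$.

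Apply this to $P=N_j$. We get sets $I_j$ with $N_j\equiv M_{I_j}$ and $N_j^c\equiv M_{I\setminus I_j}$. No $M_i$ is amenable relative to both $N_j$ and $N_j^c$. Hence $I_j=\{i:M_i\lessdot N_j\}$, and the sets $I_j$ are unique and pairwise disjoint.

If some $i$ belonged to no $I_j$, then $M_i\lessdot N_j^c$ for all $j$, and Lemma 4.1(5) would make $M_i$ amenable. So the $I_j$ partition $I$. The isomorphisms follow from Lemma 4.1(2). ∎

**Remark 4.3.** Suppose that all $M_i\in\mathcal P$. Then $(*)$ holds by definition, since the complement of each component of $M\otimes M$ has large centralizer [Is17, Corollary 2.5].

If $N_j$ is non-amenable, then $I_j\neq\emptyset$. For $i\in I_j$, the relation $N_j\lessdot M_i^c$ fails. So $N_j^c\preceq M_i^c$, that is, $M_i\preceq N_j$. By (F4), $N_j=D\otimes C$ with $D\sim_sM_i$. If $N_j$ is semiprime, then $C$ is amenable and $I_j=\{i\}$. This recovers all of Isono's theorem.

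## 5. Proof of Theorem B

To remove the stabilization, we show that $N_j$ already absorbs it. Below, $(\mathcal R,\omega)$ is an infinite product of matrix algebras with a faithful product state.

**Lemma 5.1.** *For all $r$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\xi,\eta$ be $r$-tuples of unit vectors in $L^2N$, where $N$ is a factor. Assume one of the following:*

- *(i) $N=N_1\otimes D$ with $D$ of type III₁, and $\eta$ lies in $L^2N_1\otimes\xi_\chi$ for a faithful normal state $\chi$ with $D_\chi'\cap D=\mathbb C$;*
- *(ii) $\omega$ is a trace.*

*If $d(\xi\otimes\xi_\omega,\eta\otimes\xi_\omega)<\delta$ in $N\otimes\mathcal R$, then $d(\xi,\eta)<\varepsilon$ in $N$.*

*Proof.* All estimates are coordinatewise. We may take the conjugating unitary $u$ in $N\otimes F$, where $F$ is a finite initial product of $\mathcal R$. Write $u=\sum_j a_j\otimes c_j$, where the $c_j$ are rescaled matrix units such that the vectors $\xi_\omega c_j$ are orthonormal and $c_j\xi_\omega=\lambda_j\xi_\omega c_j$. The vectors $\zeta_j=\lambda_ja_j\eta-\xi a_j$ then satisfy $\sum_j\|\zeta_j\|^2<\delta^2$.

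In case (ii), $\lambda_j=1$ and $\sum a_j^*a_j=\sum a_ja_j^*=1$, so (F6) applies.

In case (i), use (F5) to embed $F$ in $D$ so that $\chi$ is arbitrarily close to a product state with first factor $\omega|_F$. Regard the $c_j$ as elements of $D$. For $w\in\mathcal U(D_\chi)$ put $v_w=\sum_ja_jwc_j$. Since $w\eta=\eta w$,
$$v_w\eta-\xi v_w=\sum_j\zeta_jwc_j+\sum_ja_jw(c_j\eta-\lambda_j\eta c_j).$$
By the choice of embedding, the last sum is arbitrarily small, uniformly in $w$. Also $\chi(c_jc_k^*)$ is arbitrarily close to $\delta_{jk}$.

Take a symmetric probability measure of full support on a countable dense subgroup of $\mathcal U(D_\chi)$, and let $\nu_n$ be its convolution powers. By the spectral theorem and $D_\chi'\cap D=\mathbb C$, the averages $\int wxw^*\,d\nu_n$ converge strongly to $\mathbb E(x)=(\mathrm{id}\otimes\chi)(x)$ for $x\in N$. Since $u$ is unitary, we get the strong limits
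$$p_n:=\int v_w^*v_w\,d\nu_n\to\sum_{j,k}\mathbb E(a_j^*a_k)c_j^*c_k=1,$$
$$q_n:=\int v_wv_w^*\,d\nu_n\to\sum_{j,k}\chi(c_jc_k^*)a_ja_k^*=1.$$
Similarly,
$$\int\Big\|\sum_j\zeta_jwc_j\Big\|^2d\nu_n\to\sum_{j,k}\chi(c_jc_k^*)\langle\zeta_j,\zeta_k\rangle.$$
So we may assume $|||v\eta-\xi v|||<2\delta$ with respect to $\nu_n$, for large $n$.

It remains to normalize exactly. Put $h(t)=(1-\delta)\min(1,t^{-1/2})$ and $v'=h(q_n)\,v\,h(p_n)$. The defects $e=1-\int v'^*v'$ and $e'=1-\int v'v'^*$ are positive and invertible. Both $h(p_n)$ and $h(q_n)$ tend strongly to $1-\delta$. For large $n$, and with absolute constants, we therefore have
$$|||v'\eta-\xi v'|||=O(\delta),\qquad|||v'\eta|||\ge|||h(q_n)\xi v|||-O(\delta)\ge1-O(\delta).$$
Hence $\langle e\eta,\eta\rangle$ and $\langle\xi e',\xi\rangle$ are $O(\delta)$.

As $N$ is of type III, there are $b_l\in N$ with $\sum b_l^*b_l=e$ and $\sum b_lb_l^*=e'$ [KP]. To see this directly, write $e$ and $e'$ as infinite sums of terms $2^{-m}p$ with $p$ a nonzero projection, and pair the terms. To match $2^ktp$ with $tp'$, split $p'$ into $2^k$ projections equivalent to $p$.

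Adjoining the $b_l$ to $v'$ gives a family as in (F6), with error $O(\sqrt\delta)$. ∎

**Proposition 5.2.** *Let $N\otimes\mathcal R=\bigotimes_{n\geq1}(D_n,\chi_n)\otimes B$ be a factor, with all $D_n$ full. Assume one of the following:*

- *(i) $\mathcal R=R_\infty$ and all $D_n$ are of type III₁;*
- *(ii) $\mathcal R=R$, the factors $N$ and $D_n$ are of type II₁, and $\omega,\chi_n$ are traces.*

*Then $N\cong N\otimes\mathcal R$.*

*Proof.* We have $D_n\lessdot N$, so $D_n\preceq N$ by Lemma 4.1(3). Thus $N=N_0\otimes D$ with $D\sim_sD_n$. The factor $N_0$ is non-amenable, since otherwise $D_{n+1}\lessdot N\lessdot D_n$.

We may assume that $D$ is unitarily conjugate to $D_n$. In case (i) this is automatic, because both factors and both complements are of type III. In case (ii), $N_0$ is of type II₁, and we replace the decomposition of $N$ by $N_0^{1/t}\otimes D^t$ for the appropriate $t$.

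Let $\xi$ be a finite tuple of unit vectors in $L^2N$, and let $\varepsilon>0$. We make three successive approximations, each with arbitrarily small error for $d$.

1. For large $n$, the tuple $\xi\otimes\xi_\omega$ is close to a tuple in $L^2D_n^c\otimes\xi_{\chi_n}$. After conjugating $D_n$ to $D$, this tuple lies in $L^2(N_0\otimes\mathcal R)\otimes\xi_{\chi}$ for a faithful normal state $\chi$ on $D$.
2. Write $(\mathcal R,\omega)=(F,\omega_F)\otimes(\mathcal R_1,\omega_1)$ with $F$ a long initial product. We may assume that the tuple lies in $L^2(N_0\otimes F)\otimes\xi_{\omega_1}\otimes\xi_\chi$.
3. Write $D=F_1\otimes D_0$ with $F_1\cong F$. We may assume that $\chi=\omega_F\otimes\chi_0$, where $\chi_0$ has irreducible centralizer. In case (i) this follows from (F5). In case (ii) all these states are traces.

The flip of $F$ and $F_1$ is inner. Applying it, we find a tuple $\eta$ of unit vectors in $L^2(N_0\otimes F_1)\otimes\xi_{\chi_0}$ with $d(\xi\otimes\xi_\omega,\eta\otimes\xi_\omega)$ as small as we wish. By Lemma 5.1, we may assume $d(\xi,\eta)<\varepsilon$.

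Take any $\lambda\in(0,1)$ in case (i), and $\lambda=1$ in case (ii). There is $v\in D_0$ with
$$v^2=0,\qquad v^*v+vv^*=1,\qquad\|v\xi_{\chi_0}-\lambda^{1/2}\xi_{\chi_0}v\|<\varepsilon.$$
This follows from (F5) in case (i) and is trivial in case (ii). A unitary conjugate $v'\in N$ of $v$ satisfies $\|v'\xi_k-\lambda^{1/2}\xi_kv'\|<3\varepsilon$ for all $k$.

The existence of such $v'$ for all $\xi$ and $\varepsilon$ is Araki's criterion for $N\cong N\otimes R_\lambda$ [Ar]. In case (ii) it is McDuff's criterion for $N\cong N\otimes R$ [Mc]. In case (i), two multiplicatively independent values of $\lambda$ give $N\cong N\otimes R_\infty$. ∎

*Proof of Theorem B.* (1) For finite $F\subset I_j$, the factor $M_F$ is full, so $M_F\preceq N_j$ by Lemma 4.1(3). If $I_j$ is finite, write $N_j=D\otimes C$ with $D\sim_sM_{I_j}$. Then $C\lessdot N_j\lessdot D$ and $C\subset D^c$. So $C$ is amenable.

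(2) Put $L=\bigotimes_{i\in I_j}(M_i,\tau)$. By Theorem A and (F5),
$$N_j\otimes R_\infty\cong\bigotimes_{i\in I_j}(M_i\otimes R_\infty)\cong L\otimes R_\infty.$$
Taking cores as in Theorem D gives $N_j\otimes R\cong L\otimes R$. By Proposition 5.2(ii), both $N_j$ and $L$ absorb $R$.

(3) By Theorem A and Proposition 5.2(i), both $N_j$ and $M_{I_j}$ absorb $R_\infty$. Hence they are isomorphic. ∎

## 6. Proof of Theorem C and Corollary E

### Crossed products

**Proposition 6.1.** *Let $L=D\rtimes\Gamma$ be a non-amenable factor, with $D$ amenable and $\Gamma$ weakly amenable and biexact. Then $L$ is indivisible in $L\otimes B$ for every factor $B$.*

*Proof.* We adapt Ozawa's solidity argument [Oz]. We use two standard consequences of the hypotheses [BO, §§12.3, 15.1]:

- There is a map $\mu:\Gamma\to\operatorname{Prob}(\Gamma)$ with $\|\mu(gkh)-g\mu(k)\|_1\to0$ as $k\to\infty$, for all $g,h$.
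- There are finitely supported functions $\phi_n\to1$ pointwise on $\Gamma$ whose Herz–Schur norms are at most a constant $\Lambda$.

Let $N=L\otimes B=P\otimes Q$. Tensor each of $P,Q$ with $R_\infty$, and $B$ with both copies. By Lemma 4.1(4), we may thus assume that $P,Q,B$ are of type III.

Put $C=D\otimes B$, so that $N=C\rtimes\Gamma$, and put $E=L^2N\otimes_CL^2N$. Amenability of $D$ gives $L^2C\prec L^2C\otimes_BL^2C$, and hence $E\prec E_B$. If $Q\preceq C$, then $Q\lessdot B$ by (F4).

Suppose that $Q\not\preceq C$. By [Is25, Theorem C], there is a ucp map $\Psi$ on $\langle N,C\rangle$ with these properties:

- it is a pointwise σ-weak limit of convex combinations of $\operatorname{Ad}u$ with $u\in\mathcal U(Q)$;
- it is normal on $N$;
- it vanishes on $Ne_CN$.

Passing to a subnet, extend $\Psi$ to $B(L^2N)$. It fixes $P$ and $N'$ pointwise.

Fix a unit vector $\xi\in L^2N$ and put $\Phi=\langle\Psi(\cdot)\xi,\xi\rangle$. Then $\Phi(xy^{\rm op})$ is separately normal in $x,y\in N$. The projections $p_k=u_ke_Cu_k^*$ generate a copy of $c_0(\Gamma)$. By Cauchy–Schwarz, $\Phi$ vanishes on $B(L^2N)c_0(\Gamma)$.

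Identify $E$ with $L^2N\otimes\ell^2\Gamma$. Here $cu_g$ acts on the left as $cu_g\otimes\lambda_g$, and the right action is on the first leg. Denote this representation of $N\odot N^{\rm op}$ by $\pi$. Define an isometry $V:L^2N\to E$ by $V\eta=\eta\otimes\mu(k)^{1/2}$ for $\eta\in p_kL^2N$.

For $x=cu_g$, $y=c'u_h$ and such an $\eta$,
$$V^*\pi(x\otimes y^{\rm op})V\eta=\langle\lambda_g\mu(k)^{1/2},\mu(gkh)^{1/2}\rangle\,x\eta y.$$
So $V^*\pi(x\otimes y^{\rm op})V-xy^{\rm op}\in B(L^2N)c_0(\Gamma)$. For $x_i,y_i$ with finite Fourier support, we conclude that
$$\Big|\Phi\Big(\sum_i x_iy_i^{\rm op}\Big)\Big|\le\Big\|\pi\Big(\sum_i x_i\otimes y_i^{\rm op}\Big)\Big\|.\tag{8}$$

Let $m_n(cu_g)=\phi_n(g)cu_g$. The maps $m_n$ converge pointwise σ-weakly to the identity of $N$. In the representation $\pi$, the map $m_n\otimes\mathrm{id}$ is Schur multiplication by $\phi_n(st^{-1})$ on the second leg. So its norm is at most $\Lambda$. The same bound holds for the multiplier applied on the right, since $E\cong\overline E$.

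Apply (8) to $m_n(x_i)$ and $m_l(y_i)$, and take the two limits successively. Then (8) holds for all $x_i,y_i\in N$, with the constant $\Lambda^2$. In particular, for $z\in P\odot P^{\rm op}$,
$$\|z\xi\|^2=\Phi(z^*z)\le\Lambda^2\|\pi(z)\|^2.$$
A bounded \*-homomorphism of C\*-algebras is contractive. Hence $L^2N\prec E\prec E_B$ as $P$-bimodules, so $P\lessdot B$. ∎

A factor $L\in\mathcal P$ is also indivisible in every $L\otimes B$, by definition and (F5). This proves Theorem C(1).

### From finite to infinite products

**Proposition 6.2.** *Let $\mathcal F$ be a class of non-amenable full prime factors. Suppose that for all $L_1,\dots,L_n\in\mathcal F$, every non-amenable tensor factor $C$ of $L_1\otimes\dots\otimes L_n$ satisfies $L_k\preceq C$ for some $k$. Then every product (1) with all $M_i\in\mathcal F$ satisfies $(*)$.*

*Proof.* Let $L=\bigotimes_{k\in K}L_k\otimes L_0$ be any product of members of $\mathcal F$ and an amenable factor. Let $C\subset L$ be a tensor factor isomorphic to a member of $\mathcal F$. We claim that $C\sim_sL_k$ for some $k\in K$.

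The expectations onto $L_F\otimes L_0$, for finite $F\subset K$, converge to the identity. With Lemma 4.1(1), this gives $\bigoplus_FE_{L_F}\sim L^2L$. By (F3), this direct sum contains $L^2C$ as a $C$-bimodule. As $L^2C$ is irreducible, it embeds in one summand. So $C\preceq L_F$ for some finite $F$.

Thus $C\sim_sC_1$ for a tensor factor $C_1$ of $L_F$. By hypothesis and (F4), $C_1=C_2\otimes C_3$ with $C_2\sim_sL_k$ for some $k$. Primeness forces $C_3$ to be of type I, which proves the claim.

Now let $N=M\otimes M=P\otimes Q$, and let $X$ be a non-amenable component of $N$. Apply the claim to $C=\sigma_P(X\otimes1)$ in $N\otimes N$. It gives $C\preceq1\otimes N$ or $C\preceq N\otimes1$.

In the first case, (F4) gives $Q\preceq X^c$. In the second case, apply the flip of $N\otimes N$ to get $\sigma_Q(X\otimes1)\preceq1\otimes N$, and so $P\preceq X^c$. Hence $X$ is indivisible in $N$. ∎

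Non-amenable biexact factors are full and solid, hence prime [DP]. In a finite product of them, a subalgebra with expectation and non-amenable relative commutant intertwines into some $L_k^c$ [Is25, Theorem 6.6]. Applying this to $C^c$ and using (F4) verifies the hypothesis of Proposition 6.2. This proves Theorem C(2).

The Bernoulli crossed products in C(3) are full and prime. Every tensor factor of a finite product of them is stably unitarily conjugate to a subproduct [IM, Theorem C and the accompanying discussion]. So Proposition 6.2 also proves C(3). ∎

*Proof of Corollary E.* Suppose that $M\otimes R_\infty=N\otimes R_\infty$. By Theorem C, both families of components are indivisible in this factor. Lemmas 4.2 and 4.1(2) give the required bijection.

Conversely, $M\otimes R_\infty\cong\bigotimes_i(M_i\otimes R_\infty)$, and likewise for $N$. By (F5) these products do not depend on the states, so a bijection as in the statement makes them isomorphic. ∎
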